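\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\F}{{\bf F}}
\newcommand{\gb}[2]{{#1 \choose #2}_q}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1} {\em #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{\bf Explicit Optimal Subspace Codes with Polynomial Time Encoding and Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The central question of constant dimension subspace coding is to find codes of the largest possible size ${\bf A}_q(n,d,k)$. The anticode bound on this size is attained exactly by the $q$-Steiner systems. Keevash, Sah and Sawhney proved by a probabilistic argument that they exist for all large lengths satisfying the divisibility conditions. We construct them explicitly. For every fixed $q$, $k$, $d$ and every sufficiently large admissible $n$ we give a code attaining the anticode bound, with deterministic algorithms which encode bijectively and decode up to half the minimum distance in time $O(n^5)$. To our knowledge these are the first explicit infinite families of $q$-Steiner systems of strength at least two. They answer a question of Fazeli, Lovett and Vardy. The construction uses subsets of MRD codes with prescribed supports in several coordinates.
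\end{abstract}

\section{Introduction}

Subspace codes were introduced by Koetter and Kschischang \cite{KK} for error control in random network coding. The distance between two subspaces of $\F_q^n$ is $\dim(U+U')-\dim(U\cap U')$, and ${\bf A}_q(n,d,k)$ is the largest size of a set of $k$-dimensional subspaces with pairwise distance at least $d$. Write $d=2(k-t+1)$, where $1\le t<k$. The distance condition says that no $t$-dimensional subspace lies in two codewords. This gives the anticode bound \cite{WXS,EV}
$$
{\bf A}_q(n,d,k)\le \gb{n}{t}\Big/\gb{k}{t}.
$$
A code attaining it is a {\em $q$-Steiner system} $S_q(t,k,n)$: every $t$-dimensional subspace lies in exactly one codeword. Such a code can exist only if $n$ is {\em admissible}, that is, $\gb{k-i}{t-i}$ divides $\gb{n-i}{t-i}$ for $0\le i<t$.

Most explicit subspace codes are built from maximum rank-distance (MRD) codes. Chen, He, Weng and Xu \cite{CHWX}, for example, combine several lifted MRD codes by restricting the ranks in some groups of coordinates. No construction of this kind is known to reach the anticode bound when $t\ge2$. On the other hand, Keevash, Sah and Sawhney \cite{KSS} proved that $S_q(t,k,n)$ exists for all large admissible $n$. Their proof runs random processes on exponentially many subspaces, and it gives no short description of the code, no encoder and no decoder. Even for subspace designs of arbitrary index, Fazeli, Lovett and Vardy \cite{FLV} posed the problem of finding an efficient construction for large $t$. We prove the following result.

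\stm{Theorem 1.1.}{Fix a prime power $q$ and integers $1\le t<k$, and put $d=2(k-t+1)$. For every sufficiently large admissible $n$ there is a $q$-Steiner system ${\bf C}_n$ with parameters $S_q(t,k,n)$ for which deterministic algorithms, given $n$, perform the following tasks in time $O(n^5)$.

(a) Given a $t$-dimensional subspace, find the codeword containing it.

(b) Evaluate a bijection $\{1,\ldots,|{\bf C}_n|\}\to{\bf C}_n$, and its inverse.

(c) Given a subspace at distance less than $d/2$ from a codeword, find that codeword.}

The code has about $q^{t(n-k)}$ words, so the running time is polynomial in the length of one message. The algorithms use no random bits and no advice. The threshold on $n$ and the implied constant depend on $q$ and $k$ and are very large, so we make no claim of practicality. The proof does not use the theorem of \cite{KSS}, and so it also gives a new proof of existence.

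There are two constructions. The first, in Section 3, covers exactly once all $t$-dimensional subspaces which are generic over a fixed extension field. The second, in Section 4, tests a subspace for genericity in one coordinate after another. As in \cite{CHWX}, the coordinates before the first one of full rank have restricted rank. Here, however, each failed test determines the coordinate system for the next one. This makes the subspaces failing all tests sparse everywhere, and they can be absorbed locally. The result is a partition of the $t$-dimensional subspaces into clusters of bounded size, each of which is covered exactly by codewords. All choices are values of polynomials of bounded degree, which allows us in Section 5 to compute the cluster of a given subspace.

\section{Known results}

Throughout, $q,t,k$ are fixed and all constants depend only on them. An {\em edge} is a $t$-dimensional and a {\em block} is a $k$-dimensional $\F_q$-subspace. A set of edges is {\em decomposable} if it is the disjoint union of the edge sets of some blocks. Maps and tensor products are over $\F_q$ unless another field is named.

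\subsection{Lifted MRD code}

Let $U$ be a block and $\dim X\ge k$. Identify $X$ with a field containing $U$. The $q$-polynomials $a_0x+\cdots+a_{t-1}x^{q^{t-1}}$ with $a_i\in X$ form an MRD code ${\bf G}\subset\Hom(U,X)$ \cite{Del,Gab}. For every edge $T\le U$, restriction is a bijection ${\bf G}\to\Hom(T,X)$. We call a set of maps with this property {\em sharp}. Every coset of ${\bf G}$ is sharp. The graphs of the members of a sharp set decompose the set of graphs of all maps $T\to X$, $T\le U$. This is the lifted MRD code of \cite{SKK}.

\subsection{Ray-Chaudhuri--Singhi Theorem}

A {\em signed list} $\Psi$ is a finite list of blocks with signs, called its terms. Its boundary $\partial\Psi$ assigns to each edge the signed number of terms containing it.

\stm{Theorem 2.1 (Ray-Chaudhuri and Singhi \cite{RCS}).}{If $m\ge2k$ is admissible, then for every large $\lambda$ there is a multiset of blocks of $\F_q^m$ containing each edge exactly $\lambda$ times.}

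Subtracting the designs for $\lambda+1$ and $\lambda$ gives a signed list whose boundary is $1$ on every edge of $\F_q^m$.

\subsection{Definable sets over finite fields}

A {\em formula} is a first order formula in the language of rings. It may contain variables for parameters.

\stm{Theorem 2.2 (Kiefe \cite{Kiefe}).}{Every formula $\varphi(x)$ is equivalent, in all sufficiently large finite fields, to one Boolean combination of formulas $\exists y\,(g(x,y)=0)$, where $y$ is a single variable and $g$ has integer coefficients.}

\stm{Theorem 2.3 (Chatzidakis, van den Dries and Macintyre \cite{CDM}).}{For every formula there are $\epsilon,C>0$ such that, for large $N$, each subset of $\F_N^s$ which it defines with parameters has at least $\epsilon N^s$ or at most $CN^{s-1}$ elements.}

\stm{Corollary 2.1.}{Fix a formula, a prime $p$ and an integer $m$. Let $\F_N$ be a large field of characteristic $p$, and let $S\subset\F_N^s$ be defined by the formula with given parameters.

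(i) Membership in $S$ can be decided in time $O(\log^3N)$.

(ii) If $|S|\le m$, then $S$ can be listed in time $O(\log^4N)$.

(iii) If $|S|=o(N^s)$, a point outside $S$ can be found in time $O(\log^3N)$.}

\pf For (i), use Theorem 2.2 and compute greatest common divisors with $y^N-y$.

For (ii), let ${\rm Tr}$ be the absolute trace and fix $\beta_0$ of trace $1$. The condition ${\rm Tr}(\beta z)=a$ is equivalent to $\exists y\,(y^p-y=\beta z-a\beta_0)$. Run through the functions ${\rm Tr}(\beta z_i)$, with $i\le s$ and $\beta$ in a basis. Maintain a partition of $S$, and split a part whenever the current function is not constant on it. There are at most $m$ parts, each defined by at most $m$ trace conditions. Thus $O(\log N)$ applications of (i), to finitely many formulas, determine all points.

For (iii), take $\epsilon,C$ valid for all sets obtained from $S$ by fixing its first $i$ coordinates, $0\le i\le s$. Call such a set small if it has at most $CN^{s-i-1}$ elements. Then $S$ is small. A small set has at most $C/\epsilon$ fibres over the next coordinate which are not small, and a small subset of $\F_N^0$ is empty. So if $\Gamma\subset\F_N$ has more than $C/\epsilon$ elements, some point of $\Gamma^s$ is outside $S$. We test all these points. \epf

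\subsection{Previous constructions}

Lifted MRD codes can be decoded efficiently \cite{KK,SKK}. They have been enlarged by the linkage construction \cite{GT}, by its parallel version \cite{CHWX} and by further generalizations \cite{Hei,CKMP}. Blackburn and Etzion \cite{BE} showed probabilistically that the anticode bound is asymptotically correct as $n\to\infty$. For $t=1$ the $q$-Steiner systems are spreads. For $t\ge2$ the first nontrivial examples, with parameters $S_2(2,3,13)$, were found by computer \cite{BEOVW}. See \cite{LWZ} for a recent account.

We borrow several ideas. The use of an extension field to build an algebraic template, and its combination with signed designs, come from \cite{KSS}. Proposition 3.2 adapts the splitting and elimination steps of Keevash \cite{Kee}. Reducing the index of a design by linear algebra, as in Theorem 3.1, is in the spirit of the block spreading of Wilson and Blanchard \cite{Bla}. Random polynomials of bounded degree are used as in Bukh \cite{Bukh}.

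\section{Construction from MRD codes with prescribed supports}

\subsection{General construction}

Fix $\ell\ge1$ with $q^\ell\equiv1$ modulo $\prod_{i=1}^k(q^i-1)$, and put $L=\F_{q^\ell}$. Then $\ell\ge k$ and $|L|>\gb kt$. An integer $m\ge k$ is admissible if and only if $\prod_{a=i}^{t-1}(q^{k-a}-1)$ divides $\prod_{a=i}^{t-1}(q^{m-a}-1)$ for all $i<t$. Hence admissibility depends only on $m$ modulo $\ell$.

Let $E$ be an $L$-space. A map $\phi:U\to E^r$ is the same as an $L$-linear map $\hat\phi:U\otimes L^r\to E$. The image of $\hat\phi$ is the {\em support} $\spn{\phi U}$. It is the $L$-span of all components of all vectors in $\phi(U)$. We say that $\phi$ is {\em generic} on $U$ if $\hat\phi$ is injective. For a block $U$, a map $\Phi:U\to(L^{tr})^r$ is {\em $t$-generic} if it is generic on every edge of $U$.

\stm{Lemma 3.1.}{(i) Suppose that at most $\gb kt$ subspaces of an $L$-space have equal dimension and meet a subspace $\Omega$ trivially. Then they have a common complement containing $\Omega$.

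(ii) If $\phi:U\to E^r$ has the same support on all edges of the block $U$, then $\phi=g\Phi$ for a $t$-generic $\Phi$ and some $g\in\Hom_L(L^{tr},E)$, acting componentwise. In particular, $t$-generic maps exist.

(iii) If $\Phi$ is $t$-generic, then $\{g\Phi:g\in\Hom_L(L^{tr},E)\}$ is sharp, and $g\Phi$ has support ${\rm im}\,g$ on every edge.}

\pf An $L$-space is not a union of $|L|$ proper subspaces, so in (i) we can enlarge $\Omega$ one vector at a time. In (ii), let the support have dimension $a$. Then $\ker\hat\phi$ has dimension $kr-a$ and meets every $T\otimes L^r$ in dimension $tr-a$. By (i) these intersections have a common complement in $\ker\hat\phi$, of dimension $(k-t)r$. Let $\hat\Phi$ be the quotient by it. Part (iii) holds because $\hat\Phi$ is bijective on each $T\otimes L^r$. \epf

\stm{Proposition 3.1 (Lifting).}{Let ${\bf T}$ be a set of edges with a decomposition ${\bf D}$. Let $M_1,\ldots,M_h$ be $L$-spaces with $\dim_LM_i\le tr_i$, and let $\dim X\ge k$. Consider the graphs of the maps
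$$T\to M_1^{r_1}\oplus\cdots\oplus M_h^{r_h}\oplus X,\qquad T\in{\bf T},$$
whose $i$-th component has support $M_i$ for each $i$. This set of edges is decomposable. If $U\in{\bf D}$ and a map $\phi$ on $U$ has these supports on every edge of $U$, the decomposition can be chosen to contain the graph of $\phi$.}

\pf For each block of ${\bf D}$, use in the $i$-th component the maps $g\Phi_i$ with ${\rm im}\,g=M_i$, where $\Phi_i$ is $t$-generic. In the last component use a coset of an MRD code. Take the graphs of all combinations. By Lemma 3.1(ii), the $\Phi_i$ and the coset can be chosen so that $\phi$ occurs. \epf

\subsection{An exact decomposition of the generic edges}

\stm{Theorem 3.1.}{There is a constant $r\ge2$ such that the set ${\bf B}$ of edges of $(L^{tr})^r$ with support $L^{tr}$ is decomposable.}

\pf Let ${\bf T}$ be the set of edges of $L^t$ which span $L^t$ over $L$. Let ${\bf U}$ be the set of blocks all of whose edges are in ${\bf T}$. It contains the image of a $t$-generic map $U\to L^t$. Since $GL_t(L)$ is transitive on ${\bf T}$, each $T\in{\bf T}$ lies in the same number $\lambda\ge1$ of blocks of ${\bf U}$. Number these blocks by residues $\nu(T,U)\in{\bf Z}/\lambda$. We shall lift ${\bf T}$ so that every lifted edge determines one residue.

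Put $s=t\lambda|{\bf T}|$, and denote the standard basis of $L^s$ by $e_{T,i,a}$, where $T\in{\bf T}$, $i\in{\bf Z}/\lambda$ and $1\le a\le t$. Fix a basis $b_{T,1},\ldots,b_{T,t}$ of each $T$, and set
$$\omega_{T,i}=\sum_{a=1}^tb_{T,a}\otimes e_{T,i,a}\in T\otimes L^s .$$
Fix $L$-independent vectors $\epsilon_i\in L^{ts}$, $i\in{\bf Z}/\lambda$. We claim that every $U\in{\bf U}$ has a $t$-generic map $\Phi_U:U\to(L^{ts})^s$ with
$$\hat\Phi_U(\omega_{T,i})=\epsilon_{i+\nu(T,U)}\qquad(T\le U,\ i\in{\bf Z}/\lambda).\eqno(3.1)$$
The vectors $\omega_{T,i}$ with $T\le U$ are a basis of an $L$-space $Z$, so (3.1) defines an $L$-linear map $\psi$ on $Z$. Comparing the coefficients of the $e_{T',i,a}$ shows that $Z\cap(T\otimes L^s)$ is spanned by the $\omega_{T,i}$ for this one $T$. The map $\psi$ sends this intersection bijectively onto ${\rm im}\,\psi$. So $\ker\psi$ meets every $T\otimes L^s$ trivially, and it extends to a common complement $\Omega$ with $\Omega\cap Z=\ker\psi$. The quotient by $\Omega$, in a suitable basis, is the required $\hat\Phi_U$.

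Cyclic shifts act freely on the $L$-independent $\lambda$-tuples in $L^{ts}$. Let ${\bf Y}$ be a set of orbit representatives. Take as blocks the graphs of
$$g\Phi_U,\qquad U\in{\bf U},\quad g\in GL_{ts}(L),\quad (g\epsilon_i)_i\in{\bf Y}.$$
Each of their edges is the graph of a generic map $\phi:T\to(L^{ts})^s$ with $T\in{\bf T}$. Conversely, let such a $\phi$ be given. The tuple $(\hat\phi(\omega_{T,i}))_i$ is the shift of a member of ${\bf Y}$ by a unique residue $\nu$. By (3.1), a block containing the graph of $\phi$ must have $\nu(T,U)=\nu$, which determines $U$. There is exactly one $g$ with $g\Phi_U|_T=\phi$. It is invertible and satisfies $(g\epsilon_i)_i\in{\bf Y}$. So the graphs of the generic maps $\phi$ form a decomposable set.

Finally let $r=s+1$. Partition ${\bf B}$ by the support of the first component and the support of the other $s$ components. These are complementary, of dimensions $t$ and $ts$. Each part is isomorphic to the set just decomposed. \epf

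The constant $r$ keeps this meaning from now on.

\subsection{Exchanging signed lists}

\stm{Proposition 3.2.}{Let $\Psi$ be a signed list in a space $A$ with $\partial\Psi\ge0$. There are a finite space $B\supseteq A$ and a signed list in $B$ with the same boundary, whose negative terms are pairwise edge-disjoint and contain no edge of $A$.}

\pf Let ${\bf G}$ be the MRD code of Section 2.1 on $\F_{q^k}$, and let $h$ be the monic $q$-polynomial of $q$-degree $t$ vanishing on a chosen edge. Let $\Upsilon^+$ and $\Upsilon^-$ be the sets of graphs of ${\bf G}$ and of $h+{\bf G}$. They decompose the same set of edges in $\F_{q^k}^2$. Let $U^+$ and $U^-$ be the graphs of $0$ and $h$. They meet in an edge, and every block of $\Upsilon^-$ meets $U^+$ in dimension at most $t$. To {\em glue} a copy of $\F_{q^k}^2$ to a space, we identify one of its subspaces with a subspace of that space and adjoin the remaining coordinates as new ones.

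To {\em split} a term $\pm U$, glue a copy along $U^+=U$ and replace the term by $\pm(\Upsilon^--(\Upsilon^+\setminus U^+))$. This preserves the boundary. Each edge of $U$ is now in one new term, of the same sign, and each new edge is in at most one term of each sign. Split all terms, obtaining a space $B_1$. Then split all terms again. Every edge outside $A$ now lies in at most one negative term.

Call a term {\em near} if it contains an edge $T$ of $A$. After the first round each term contained at most one edge of $A$. Hence distinct near terms come from distinct copies of the second round, and a near term meets $B_1$ exactly in $T$. Since $\partial\Psi(T)\ge0$, we can pair every negative near term $U''$ with its own positive near term $U'$ on the same edge $T$. Then
$$U'\cap U''=(U'+U'')\cap B_1=T.$$
For each pair, glue a copy along $U^++U^-=U'+U''$, with $U^+=U'$ and $U^-=U''$. Replace $U'-U''$ by $(\Upsilon^-\setminus U^-)-(\Upsilon^+\setminus U^+)$.

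The boundary is unchanged, and no negative term now contains an edge of $A$. An edge of a new negative term is of one of three kinds. It may involve the coordinates just adjoined for its pair. It may lie in $U''$ and differ from $T$, and then its only previous negative term has been removed. Or it may lie in $U'+U''$ but in neither summand. In the last case it involves the new coordinates of two copies of the second round, so it lies in no earlier term. In all three cases it lies in the copy glued for no other pair. So the negative terms are edge-disjoint. \epf

\section{Construction in several adaptive coordinates}

\subsection{General construction}

Put $j=t^2r+2$ and $n_1=\ell(1+2tr(j+t))$. For large admissible $n$ write $n=en_1+\kappa$ with $2k\le\kappa<2k+n_1$. Let
$$N=q^{\ell e},\qquad \F=\F_N\supset L,\qquad E=\F^{2t},\qquad P=|E|=N^{2t},$$
and fix an $\F_q$-subspace $K\subset\F$ of dimension $\kappa$. We identify $\F_q^n$ with
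$$V=\F\oplus(E^r)^j\oplus(E^t)^r\oplus K,$$
and call the coordinates $f,x_1,\ldots,x_j,x_*,x_K$.

A {\em $q$-polynomial map} between powers of $\F$ has the form $z\mapsto\sum_{i<c}C_iz^{q^i}$, with matrices $C_i$ over $\F$ and powers taken componentwise. The constant $c$ is chosen below. If the $C_i$ are uniformly random, the restriction to any subspace $A$ of dimension at most $c$ is a uniformly random linear map. Indeed, the $\F$-span of the functionals $z\mapsto z_a^{q^i}$ in $\Hom(A,\F)$ grows with the range of $i$ until it is stable under Frobenius. It is then spanned by $\F_q$-valued functionals and separates the points of $A$, so it is all of $\Hom(A,\F)$.

A {\em name of depth $h$}, $0\le h\le j$, is a sequence $w=(w_0,\ldots,w_h)$ with $w_0\in\F^t$ and $w_i\in E^{tr-1}$ for $i\ge1$. Let $M_i$ be the $L$-span of the tuple $w_i$. Each subspace is spanned by $O(1)$ tuples of a given length, and we call the lexicographically least one {\em canonical}.

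Each name $w$ of depth $h<j$ is given two $q$-polynomial maps. They define an automorphism $\sigma_w$ of $V$ in two steps. First add to $x_*$ the value of the first map on all the other coordinates. Then add to $x_{h+1}$ the value of the second map on all the other coordinates. Put
$$\alpha_w=\sigma_{(w_0,\ldots,w_h)}\cdots\sigma_{(w_0,w_1)}\sigma_{(w_0)},\qquad F_w=x_{h+1}\alpha_w .$$
At depth $j$ put $\alpha_w=\alpha_{(w_0,\ldots,w_{j-1})}$. At every depth let
$$G_w=(x_{h+1},\ldots,x_j,x_*)\,\alpha_w:V\to(E^{j+t-h})^r .$$
Note that $\sigma_w$ preserves $f,x_1,\ldots,x_h$ and $x_K$.

An edge $T$ is labelled as follows. Start with the canonical $w_0$ spanning $\spn{fT}$. Given a name $w$ of depth $h$, stop if $h=j$ or if $F_w$ is generic on $T$. Otherwise append the canonical tuple spanning $\spn{F_wT}$ and continue. The {\em label} of $T$ is $(M_0,\ldots,M_h;Q)$, where $Q=\spn{G_wT}$. A {\em cell} is the set of edges with a given label. It consists of those edges of the {\em flat}
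$$A=\alpha_w^{-1}(M_0\oplus M_1^r\oplus\cdots\oplus M_h^r\oplus Q^r\oplus K)\eqno(4.1)$$
whose supports in these coordinates are exactly $M_0,\ldots,M_h,Q$.

The cell is {\em regular} if $h<j$. Then $Q$ can be any $tr$-dimensional $L$-subspace of $E^{j+t-h}$ on which the first projection to $E$ is injective. The cell is {\em exceptional} if $h=j$. Then $Q$ can be any $L$-subspace of $E^t$ of dimension at most $tr$. Flats have bounded dimension, and the isomorphism type of a cell depends only on the dimensions in its label and on $\kappa$.

\stm{Proposition 4.1.}{Every regular cell is decomposable. The indicator of an exceptional cell is the boundary of a signed list in its flat. In particular $\gb kt$ divides the size of every cell.}

\pf A regular cell is a lift of the copy of ${\bf B}$ in $Q^r$, so Theorem 3.1 and Proposition 3.1 apply. For an exceptional cell, apply M\"obius inversion to the supports. Its indicator is an integer combination of the indicators of all edges in the subspaces obtained from (4.1) by shrinking $M_0,\ldots,M_j,Q$. These subspaces have dimension at least $2k$ and congruent to $n$ modulo $\ell$. So Theorem 2.1 applies to them. \epf

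Apply Proposition 3.2 to each of the finitely many types of exceptional cells. We obtain a constant $b\ge1$ such that the space $B$ can always be taken to be $A\oplus\F_q^b$. Choose $c$ to be at least $\ell(t+b)$ and at least the dimension of every flat.

\subsection{Absorbing the exceptional cells}

An {\em exceptional name} is a pair $u=(w,z)$, where $w$ has depth $j$ and $z\in(E^t)^{tr}$. It defines a flat $A=A_u$ by (4.1), with $Q$ the span of $z$. Each exceptional cell has a canonical name, in which all tuples are canonical. A {\em root pair} is a pair $\gamma=(w_0,Q)$ with $w_0\in\F^t$ and $Q$ as in a label of depth $0$. When $w_0$ is canonical we identify $\gamma$ with the corresponding regular cell. Names which are not canonical are included in the analysis so that the final conditions will be first order.

A {\em candidate} for $u$ consists of vectors $y_1,\ldots,y_b\in V$ with $x_K=0$ and a $q$-polynomial map $\rho:\F\to(E^r)^j\oplus(E^t)^r$. It determines
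$$W=\spn{fA}+\sum_iLf(y_i)\subset\F,\qquad \tilde B=A\oplus\F_q^b\oplus W,$$
and a linear map
$$\iota:\tilde B\to V,\qquad \iota(a,\xi,v)=a+\sum_i\xi_iy_i+(v,\rho(v),0).$$
The candidate is {\em sound} if the following conditions hold.

\medskip
(S1) The elements $f(y_1),\ldots,f(y_b)$ are $L$-independent modulo $\spn{fA}$.

(S2) The map $F_{w_0}\iota$ is generic on $\tilde B$ for every $w_0\in\F^t$ whose span is contained in $W$ but not in $\spn{fA}$.
\medskip

The candidate {\em claims} the root pair $(w_0,Q)$ if there is a block $U\le\tilde B$ with $\dim(U\cap A)<t$ such that $w_0$ spans $\spn{f\iota U}$ and $Q\le\spn{G_{w_0}\iota U}$. A candidate claims $O(1)$ root pairs.

\stm{Theorem 4.1 (Absorption).}{Suppose that a candidate for the canonical name of an exceptional cell is sound. Then the union of this cell and all regular cells claimed by the candidate is decomposable.}

\pf By (S1), some $w_0$ satisfies the hypothesis of (S2). Hence $\iota$ is injective, and we regard $\tilde B$ as a subspace of $V$. On its summand $W$ the map $f$ is the identity. By Propositions 4.1 and 3.2, the exceptional cell is the boundary of a signed list in $B=A\oplus\F_q^b$ whose negative terms are edge-disjoint and meet $A$ in dimension less than $t$.

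{\em Step 1: we make the support of $f$ constant on each negative term.} Write a negative term as $U=R\oplus Y$, where $R=U\cap A$. By (S1), $f$ sends a basis of $Y$ to elements which are $L$-independent modulo $\spn{fA}$. Since $\ell\ge k$, there is an $L$-linear $\chi:W\to L$ which vanishes on $\spn{fA}$ and makes $\chi f$ injective on $Y$. The map $\phi=\chi f|_U$ has kernel $R$, so it has support $L$ on every edge. By Lemma 3.1(ii) it factors through a $t$-generic $\Phi:U\to L^t$.

Let $X=\ker\chi$, viewed in the summand $W$ of $\tilde B$, and let
$${\bf G}=\{g\Phi:g\in\Hom_L(L^t,X)\}.$$
Choose $v\in W$ with $\chi(v)=1$, and write $f|_U=\phi v+\eta$ with $\eta:U\to X$. Both ${\bf G}$ and ${\bf G}-\eta$ are sharp, and $U$ is the graph of $0\in{\bf G}$. So we may replace $-U$ by the graphs of the nonzero members of ${\bf G}$, with positive sign, and the graphs of the members of ${\bf G}-\eta$, with negative sign.

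On the graph of $g\Phi-\eta$ the map $f$ is $\phi v+g\Phi$. It factors through $\Phi$, so it has the same support $M$ on every edge. Moreover $\chi(M)\ne0$, so $M$ is not contained in $\spn{fA}$. Do this for every negative term. The new negative terms still meet $A$ in dimension less than $t$. They are edge-disjoint: use sharpness for terms coming from the same $U$, and projection to $B$ otherwise.

{\em Step 2: we place each negative term in a decomposition of claimed cells.} Let $U$ be a new negative term, let $M$ be its support under $f$, and let $w_0$ be the canonical tuple spanning $M$. Write $G=G_{w_0}$ and $H=\spn{GU}$. By (S2), $\hat G:U\otimes L^r\to H$ is bijective, and the first projection to $E$ is injective on $H$. So $(w_0,Q)$ is a claimed regular cell for every $tr$-dimensional $Q\le H$.

Let $U_0$ be a block in a decomposition of ${\bf B}$. Since $\hat G$ is bijective, there is an $L$-linear $\theta:H\to L^{tr}$ such that $\theta G$ maps $U$ isomorphically onto $U_0$. It is surjective. Consider the union of the cells $(w_0,Q)$ with $Q$ complementary to $\ker\theta$ in $H$. In the coordinates $\alpha_{w_0}$, after splitting $H=L^{tr}\oplus\ker\theta$, this is the set of graphs of maps
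$$T\to M\oplus\big((\ker\theta)^r\oplus K\big),\qquad T\in{\bf B},$$
whose first component has support $M$. The block $U$ is the graph of a map on $U_0$ with this support on every edge. By Proposition 3.1, the union has a decomposition ${\bf D}_U$ containing $U$.

Different negative terms $U,U'$ use different cells. This is clear if their supports under $f$ differ. Otherwise $G$ is generic on $\tilde B$ by (S2), so $\spn{GU}\cap\spn{GU'}=\spn{G(U\cap U')}$, which has dimension less than $tr$.

Now take the positive terms, the blocks of all the sets ${\bf D}_U\setminus\{U\}$, and decompositions of the remaining claimed cells. The boundary of this collection is the indicator of the required union, and all its signs are positive. It is therefore a decomposition. \epf

\subsection{Choosing the maps and the candidates}

Let $m$ and then $D$ be large constants. For $0\le h<j$, the coefficients of the two maps defining $\sigma_w$ at depth $h$ will be $\Theta_h(w)$. For $1\le i\le m$, the $i$-th candidate for $u$ will be $\Xi_i(u)$. Here $\Theta_h$ and $\Xi_i$ are polynomial maps over $\F$ of total degree at most $D$. Their coefficients form a vector in $\F^{O(1)}$, which we call the {\em seed}.

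A candidate for $u$ is {\em clear} if it is sound and none of the root pairs it claims is claimed by a candidate for an exceptional name other than $u$. The seed is {\em good} if it has the following two properties.

\medskip
(G1) Every exceptional name has a clear candidate.

(G2) For every root pair $\gamma$ and every $i$, fewer than $m$ exceptional names have an $i$-th candidate claiming $\gamma$.

\stm{Theorem 4.2.}{For suitable constants $m$ and $D$, a uniformly random seed is good with probability $1-o(1)$ as $n\to\infty$.}

\pf A random polynomial of degree at most $D$ takes independent uniform values at any $D$ distinct points. If $X$ is a sum of $D$-wise independent variables in $[0,\beta]$, with mean at most $\mu$, then expanding $X^D$ gives
$$\Pr[X\ge\tau(\mu+\beta)]=O(\tau^{-D}).\eqno(4.2)$$
There are $N^{O(1)}$ names, root pairs and subspaces of dimension at most $c$, with an exponent independent of $m$ and $D$.

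{\em Step 1: the coordinates.} Fix a subspace $A$ with $\dim A\le c$ and a name $w$ of depth $h<j$, and condition on $\Theta_0,\ldots,\Theta_{h-1}$. The coordinate $x_*$ has $P^{tr}$ values. So, except with probability $O(P^{-tr})$, after the first step of $\sigma_w$ no nonzero vector in the image of $A$ has $x_{h+1}$ as its only nonzero coordinate. When this holds, the second step makes $F_w|_A$ a uniformly random linear map.

In particular, $F_{w_0}$ fails to be generic on $A$ with probability $O(1/P)$. There are $N^t$ tuples $w_0$. By (4.2) and a union bound, with probability $1-o(1)$ we have the following.

\medskip
(T1) For each $A$ with $\dim A\le c$, at most $N^{1/2}$ tuples $w_0$ have $F_{w_0}$ not generic on $A$.
\medskip

Next fix a subspace $R$ of dimension $t-1$. Let $Z_h$ be the number of names $w$ of depth $h$ with $\spn{fR}\le M_0$ and $\spn{x_i\alpha_wR}\le M_i$ for $1\le i\le h$. Then $Z_0\le N^t$. A name counted by $Z_h$ has at most $P^{tr-1}$ extensions counted by $Z_{h+1}$. Their expected number is
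$$O\big(P^{tr-1}(P^{-(t-1)r}+P^{-tr})\big)=O(P^{r-1}).$$
Apply (4.2) at each depth with $\tau=N^{1/j}$. With probability $1-o(1)$, for all $R$ and $h$,
$$Z_{h+1}=O\big(N^{1/j}(P^{r-1}Z_h+P^{tr})\big).$$
Hence $Z_j=O(NP^{(r-1)j+tr})$. There are $P^{t^2r}$ tuples $z$, and $N\le P^{1/2}$. This gives a second property.

\medskip
(T2) Each $R$ of dimension $t-1$ lies in $A_u$ for $O(P^{(r-1)j+tr+t^2r+1/2})$ exceptional names $u$.
\medskip

From now on fix the $\Theta_h$ so that (T1) and (T2) hold.

{\em Step 2: one candidate.} Take a uniformly random candidate for $u$, and put $A=A_u$. Each $G_{w_0}$ is bijective on the subspace $f=x_K=0$ of $V$. Also $\dim W\le c$. Hence, conditionally on the elements $f(y_i)$, we have
$$G_{w_0}\iota|_Y\ \hbox{is uniformly random whenever $Y\le\tilde B$ and $Y\cap A=0$.}\eqno(4.3)$$

Condition (S1) fails with probability $O(1/N)$. A fixed tuple whose span is not contained in $\spn{fA}$ has its span in $W$ with probability $O(1/N)$. So, by (T1), except with probability $O(N^{-1/2})$, $F_{w_0}$ is generic on $A$ for all $O(1)$ tuples in (S2). By (4.3), each such $F_{w_0}\iota$ is then generic on $\tilde B$ except with probability $O(1/P)$. Therefore
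$$\Pr[\hbox{the candidate is not sound}]=O(N^{-1/2}).\eqno(4.4)$$

Let $\pi(u,\gamma)$ be the probability that the candidate claims $\gamma=(w_0,Q)$. Write $G=G_{w_0}$ and $P_1=|E^{j+t}|=P^{j+t}$. For $R$ of dimension $t-1$ put $a(R)=\dim_L(Q\cap\spn{GR})$. A block $U\le\tilde B$ with $\dim(U\cap A)<t$ lies in some $R\oplus Y$, with $R\le A$ of dimension $t-1$ and $Y\cap A=0$. Suppose that $Q\le\spn{G\iota U}$. Then, modulo $\spn{GR}$, a fixed space of dimension $tr-a(R)$ lies in the span of $O(1)$ vectors which are uniform and independent by (4.3). This has probability $O(P_1^{a(R)-tr})$. Thus
$$\pi(u,\gamma)=O\Big(\sum_{R\le A_u}P_1^{a(R)-tr}\Big).$$
A basis of $R$ gives $(t-1)r$ vectors of $E^{j+t}$ under $G$. If $a(R)=a$, they have rank at most $(t-1)r-a$ modulo $Q$. So there are $O(N^{t-1}P_1^{(t-1)r-a})$ subspaces $R\le V$ with $a(R)=a$. Summing over $u$ and using (T2), we obtain
$$\sum_u\pi(u,\gamma)=O\big(P^{(r-1)j+tr+t^2r+1/2}N^{t-1}P_1^{-r}\big)=O(P^{t^2r+1-j})=O(1/P).\eqno(4.5)$$

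{\em Step 3: all candidates.} Take $D\ge2m$, so that any $2m$ candidates are independent. By (4.5), for fixed $\gamma$ and $i$, the probability that $m$ names have an $i$-th candidate claiming $\gamma$ is $O(P^{-m})$. A union bound proves (G2) when $m$ is large.

Suppose that $u$ has no clear candidate. Then each of its $m$ candidates is unsound or has a {\em witness}, namely a candidate for another name which claims a common root pair. Fix which candidates are unsound and which witnesses coincide. There are $O(1)$ such patterns. We sum the probability over the choices of witnesses, treating the candidates of $u$ in order.

An unsound candidate contributes a factor $O(N^{-1/2})$ by (4.4). A candidate with a new witness claims $O(1)$ root pairs, so summing over that witness contributes $O(1/P)$ by (4.5). A candidate with an earlier witness must claim one of $O(1)$ root pairs already determined, which also has probability $O(1/P)$ by (4.5). So $u$ has no clear candidate with probability $O(N^{-m/2})$. A union bound proves (G1) when $m$ is large. \epf

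\section{Explicit optimal codes}

\subsection{Encoding and decoding}

\noindent{\bf Proof of Theorem 1.1.} Note that $\log N=\Theta(n)$. We construct $\F$ in time $O(n^5)$ by Shoup's deterministic algorithm \cite{Sho}, and find $L$ and $K$ by linear algebra.

{\em The seed.} The maps $\alpha_w$, $\alpha_w^{-1}$ and $\iota$ are given by fixed polynomial expressions in the seed, the names and their arguments. Every space occurring in the definitions of soundness and claiming consists of boundedly many linear combinations of explicitly given vectors. So these two conditions are Boolean combinations of polynomial equations, with the elements of $L$ and $K$ as parameters. Clearness, (G1) and (G2) add only quantifiers over names and over bases of $Q$. Thus all these conditions are expressed by formulas which depend on $n$ only through the bounded integer $\kappa$. By Theorem 4.2 and Corollary 2.1(iii), we can compute a good seed deterministically.

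{\em The code.} For each exceptional cell, take the first clear candidate of its canonical name. The union of the cell and the regular cells claimed by this candidate is a {\em cluster}. By clearness these clusters are disjoint. Each remaining regular cell is a cluster by itself. The clusters partition the edges of $V$. They have bounded size, and they are decomposable by Theorem 4.1 and Proposition 4.1. Let ${\bf C}_n$ be the union of the lexicographically first decompositions of all clusters. It is a $q$-Steiner system $S_q(t,k,n)$.

{\em Task (a).} Given an edge, compute its label by the procedure of Section 4.1. This takes $O(1)$ operations in $\F$. We then find its cluster as follows.
\begin{itemize}
\item If the cell is exceptional, find the first clear candidate of its canonical name by Corollary 2.1(i), and list the cells claimed.
\item If the cell is regular of positive depth, it is a cluster by itself.
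\item If the cell is a root pair $\gamma$, then for each $i\le m$ list the exceptional names whose $i$-th candidate claims $\gamma$. This is possible by (G2) and Corollary 2.1(ii). Test whether one of them is canonical and has the $i$-th candidate as its first clear candidate. If so, $\gamma$ lies in the cluster of that name. Otherwise $\gamma$ is a cluster by itself.
\end{itemize}
This takes time $O(n^4)$. The cluster has boundedly many edges, so its first decomposition is found by exhaustive search. We output the block containing the given edge.

{\em Task (b).} An {\em index} is a pair consisting of a label and an integer between $1$ and the size of its cell divided by $\gb kt$. By Proposition 4.1, each cluster has as many indices as blocks. Match them in lexicographic order. By the proof of (a), this bijection between indices and codewords can be evaluated in both directions in time $O(n^4)$.

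It remains to number the indices. There are boundedly many possibilities for the depth and the dimensions in a label, and these determine the size of the cell. For each possibility, a label is a tuple of arbitrary subspaces of prescribed dimensions, except that in a regular label $Q$ is given by a subspace of $E$ and an arbitrary $L$-linear map from it to $E^{j+t-h-1}$. Subspaces of bounded dimension can be numbered, and recovered from their numbers, in time $O(n^3)$ by enumerative coding \cite{SE}. Mixed radix notation completes the numbering.

{\em Task (c).} Let $Z$ have distance at most $k-t$ from a codeword $U$. Then $\dim Z\le2k-t$ and
$$2\dim(Z\cap U)\ge\dim Z+t\ge\dim(Z\cap U)+t .$$
So $Z$ and $U$ share an edge. Apply (a) to each of the boundedly many edges of $Z$, and output the codeword within distance $k-t$. It is unique because ${\bf C}_n$ has minimum distance at least $2(k-t+1)$. \epf

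\subsection{Some consequences}

The integer $k$ is admissible, and hence so is every larger $n\equiv k\pmod\ell$. For the lengths treated in \cite{CHWX} we get the following result.

\stm{Corollary 5.1.}{Let $d$ be even with $4\le d\le2k$, and put $t=k-\frac d2+1$. For all large $s$ with $\ell\mid sk$, the value
$${\bf A}_q((s+1)k,d,k)=\prod_{i=0}^{t-1}\frac{q^{(s+1)k-i}-1}{q^{k-i}-1}$$
is attained by a code which can be encoded, and decoded up to half its minimum distance, in deterministic time $O(s^5)$.}

Theorem 1.1(b) also answers the question of \cite{FLV}, for every fixed $t$ and with the smallest possible index.

\stm{Corollary 5.2.}{For all $q$ and $1\le t<k$, and all large admissible $n$, the blocks of a simple nontrivial $t$-$(n,k,1)$ design over $\F_q$ can be listed deterministically in time $O(n^5)$ per block.}

\section{Conclusion}

We have constructed optimal constant dimension codes, with deterministic polynomial time encoding and decoding, for all fixed $q$, $k$, $d$ and all large admissible lengths. The construction combines an exact decomposition of the generic edges with a sequence of adaptively chosen coordinates, and it reduces the whole code to clusters of bounded size which can be located efficiently. It says nothing about short lengths such as $n=2k$, or about the $q$-Fano plane. It also remains open to make the running time polynomial in $k$ and $\log q$.

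\end{document}
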